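# Free Field Realizations of Affine Current Superalgebras at Arbitrary Level, Screening Charges and the Critical Centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the image of the Wakimoto realization of an affine current superalgebra at every level, including the critical one. A free field expression belongs to the image exactly when it satisfies conditions of rank one, attached to simple roots and linked by odd reflections. The image was previously known at generic level, where it is the joint kernel of the screening charges. We give explicit conditions on the level under which that description holds. They are also necessary for simply laced Lie algebras and for $sl(m|n)$ with distinguished simple roots. At the critical level we obtain the Harish-Chandra image of the centre. All basic Lie superalgebras are covered, with $gl(n|n)$ in place of $psl(n|n)$.

*PACS:* 11.25.Hf

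*Keywords:* Affine current superalgebra; Wakimoto realization; Screening charge; Critical level

## 1 Introduction

Wakimoto's realization of $SL(2)$ current algebra [1] was extended to all simple Lie algebras by Feigin and Frenkel [2]. Rasmussen [3] gave explicit currents and screening currents for basic Lie superalgebras. Recently Genra, Iwane and Nakatsuka [4] constructed this realization geometrically. They proved that at *generic* level its image is the joint kernel of the screening charges, as was known for Lie algebras [5]. Special levels have been analysed in rank one [6, 7, 8].

Conformal field theory mostly needs rational levels, and the centre is non-trivial only at the critical level. A generic statement covers neither case. Here we characterize the image at *every* level. We then use this characterization to study when the screening description survives.

We also obtain a super version of the Feigin–Frenkel theorem on the centre [9]. To our knowledge, the centre has so far been determined only for $gl(1|1)$ [10], $gl(n|1)$ [11] and $osp(1|2n)$ [12]. The general problem is raised in [11].

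Several ingredients come from earlier work. For Lie algebras, the factorization of the realization through Levi subalgebras is explained in [13]. Braverman, Finkelberg and Nakajima [14] describe principal $W$-algebras as intersections of Virasoro–Heisenberg algebras, which is the closest analogue of our main theorem. Rank one conditions also govern the finite dimensional Harish-Chandra theorem [15]. Multiple screening charges and their quantum group relations go back to [16, 17].

Section 2 sets up notation and states what we take from [3, 4].

In Section 3 we prove a descent property of symbols, which does not involve the level.

In Section 4 we lift this property to the free fields. This gives the main result, Theorem 1.

In Section 5 we compare the image with the kernel of the screening charges (Theorem 2).

In Section 6 we determine the centre at the critical level (Theorem 3).

Section 7 gives examples and Section 8 lists what remains open. Appendix A proves three auxiliary properties of the currents.

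## 2 Notation

Let $\mathfrak g=\mathfrak g^0\oplus\mathfrak g^1$ be a simple Lie algebra, a basic Lie superalgebra other than $psl(n|n)$, or a Levi subalgebra of one of these containing the Cartan subalgebra $\mathfrak h$. This includes every $gl(m|n)$, and simple roots are always linearly independent. The invariant form $(\,,)$ identifies $\mathfrak h$ with $\mathfrak h^*$. We fix the positive even roots and write $W$ for the Weyl group of $\mathfrak g^0$.

Let $\Pi$ be a set of simple roots, with Weyl vector $\rho$, raising subalgebra $\mathfrak n$ and supergroup $N=\exp\mathfrak n$. For isotropic $\alpha\in\Pi$, the odd reflection $r_\alpha\Pi$ replaces $\alpha$ by $-\alpha$, and replaces $\eta\in\Pi$ by $\eta+\alpha$ whenever $(\alpha,\eta)\ne0$.

Consider a connected graph $\Gamma$ whose vertices are sets of simple roots and whose edges are odd reflections. We call $\Gamma$ *sufficient* if

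- the reflections in the non-isotropic simple roots occurring in $\Gamma$ generate $W$, and
- every root is $W$-conjugate to a multiple of a simple root occurring in $\Gamma$.

The graph of all sets of simple roots is sufficient, and so is any spanning tree of it. Indeed, every simple root of $\mathfrak g^0$, or its half, becomes simple after odd reflections, and the isotropic roots of each component are $W$-conjugate up to sign [18]. A single vertex suffices for Lie algebras and for $osp(1|2n)$. It also suffices for the type I algebras $gl(m|n)$, $sl(m|n)$ and $osp(2|2n)$ if $\Pi$ is *distinguished*, meaning that it contains only one odd root.

A subset $I\subset\Pi$ gives a decomposition $\mathfrak g=\mathfrak u_I^-\oplus\mathfrak l_I\oplus\mathfrak u_I$ with Levi subalgebra $\mathfrak l_I$. Put
$$\mathfrak p_I=\mathfrak l_I\oplus\mathfrak u_I^-,\qquad U_I=\exp\mathfrak u_I,\qquad N_I=\exp(\mathfrak n\cap\mathfrak l_I).$$
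The index $\{\alpha\}$ is abbreviated to $\alpha$.

The universal current superalgebra $V_t(\mathfrak g)$ is the vertex superalgebra freely generated by currents with
$$J_x(z)J_y(w)\sim\frac{t(x,y)-\frac12\,\mathrm{str}_{\mathfrak g}(\mathrm{ad}\,x\ \mathrm{ad}\,y)}{(z-w)^2}+\frac{J_{[x,y]}(w)}{z-w}.\tag{1}$$
For simple $\mathfrak g$ this means $t=k+h^\vee$. The critical level is $t=0$. The generators of $\pi=V_t(\mathfrak h)$ are written $a_h$; they are the fields $\sqrt t\,\partial\varphi$ of [3]. For $t\neq0$ and a root $\nu$ we put
$$\kappa_\nu=\frac{(\nu,\nu)}{2t}.$$
"Weight" always means $\mathfrak h$-weight, and "degree" means conformal weight above the ground state.

For $U=N$, $N_I$ or $U_I$, let $M(U)$ be the system of ghosts $(\beta_\nu,\gamma^\nu)$ attached to weight homogeneous coordinates on $U$. These ghosts are fermionic when $\nu$ is odd. Expressions $\sum f_\nu(\gamma)\partial\gamma^\nu$ are called one-forms.

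For $x$ in the Lie superalgebra $\mathfrak u$ of $U$, let $S_x$ be the normal ordered vector field generating $u\mapsto e^{-\epsilon x}u$. Functions and one-forms have no components of positive weight, so the $S_x$ form a current superalgebra of level zero. The $\beta$'s are recovered from them by a triangular substitution. Hence
$$M(U)=\mathcal U\big(\mathfrak u((z))\big)\otimes_{\mathcal U(\mathfrak u[[z]])}\mathbb C[JU].\tag{2}$$
Here $\mathcal U$ denotes the enveloping algebra, and $\mathbb C[JX]$ is the algebra of differential polynomials on $X$. In particular, $M(U)$ does not depend on the coordinates.

The free field algebra is $\mathcal F=\mathcal F^\Pi=M(N)\otimes\pi$. Its Fock module with $a_{h,0}=\lambda(h)$ is $\mathcal F(\lambda)$, with ground state $|\lambda\rangle$. We use two results of [3, 4]; see [2, 13] for Lie algebras.

First, for every $t$ there is a weight preserving homomorphism $V_t(\mathfrak g)\to\mathcal F$ of the form
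$$J_x=-\sum_{\nu>0}:[\mathrm{Ad}(n)x]^\nu S_\nu:+\sum_j[\mathrm{Ad}(n)x]^ja_j+\omega_x.\tag{3}$$
The brackets are the components along the root vectors and along a basis of $\mathfrak h$, regarded as functions of $n\in N$. The anomalous term $\omega_x$ is a one-form, polynomial in $t$.

Second, for $t\ne0$ and $\alpha\in\Pi$, the currents supercommute up to total derivatives with the screening current
$$s_\alpha(z)=z^{-(\alpha,\lambda)/t}S_\alpha(z)E^-_\alpha(z)E^+_\alpha(z),\qquad E_\alpha^\pm(z)=\exp\Big(\pm\sum_{m>0}\frac{a_{\alpha,\pm m}z^{\mp m}}{mt}\Big),\tag{4}$$
which maps $\mathcal F(\lambda)$ to $\mathcal F(\lambda-\alpha)$. With $Q_\alpha=\mathrm{Res}\,s_\alpha(z)$, the image of (3) therefore lies in
$$K=K^\Pi=\bigcap_{\alpha\in\Pi}\ker Q_\alpha\subset\mathcal F.$$

Appendix A shows that both results pass to Levi subalgebras. It also proves the following two properties.

**(P1)** A weight vector of $\mathcal F$ annihilated by the currents $\mathfrak n[[z]]$ has weight in $\mathbb Z_{\ge0}\Pi$. If its weight is zero, it lies in $\pi$.

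**(P2)** For $t\ne0$ the Sugawara tensor equals $T_{\rm ghost}+\frac1{2t}(:a\cdot a:-2\partial a_\rho)$.

Writing $n=n_Iu$ with $n_I\in N_I$ and $u\in U_I$ gives
$$\mathcal F=M(U_I)\otimes\big(M(N_I)\otimes\pi\big),\qquad Q_\alpha=1\otimes Q_\alpha\quad(\alpha\in I).\tag{5}$$
The second factor is the free field algebra of $\mathfrak l_I$. So (3), applied to $\mathfrak l_I$, defines a homomorphism
$$\mathcal F_I:=M(U_I)\otimes V_t(\mathfrak l_I)\longrightarrow\mathcal F.\tag{6}$$
Thus $\mathcal F_\alpha$ is generated by free fields together with the Wakimoto currents of a single $sl(2)$, $osp(1|2)$ or $gl(1|1)$. For isotropic $\alpha$, the subalgebras $\mathfrak l_\alpha$ and $\mathfrak u_\alpha$ are unchanged by $r_\alpha$. Hence
$$\mathcal F^\Pi_\alpha=\mathcal F^{r_\alpha\Pi}_{-\alpha}.\tag{7}$$

## 3 Symbols of the Differential Operator Realization

Filter $\mathcal F_I$ by *order*, giving order $0$ to the $\gamma$'s and order $1$ to the $\beta$'s and the currents. Derivatives do not change the order. The algebra of symbols is $\mathbb C[JX_I]$, where $X_I=U_I\times\mathfrak p_I$. At $(u,y)\in X_I$, the symbol of $S_x$ is $-(y,x)$ for $x\in\mathfrak u_I$, and the symbol of the Levi current of $x\in\mathfrak l_I$ is $(y,x)$. Define
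$$\mu_I:X_I\to\mathfrak g,\qquad\mu_I(u,y)=\mathrm{Ad}(u^{-1})y.$$

The anomalous terms have order $0$. On symbols, therefore, (3) is the pull-back by $\mu_\emptyset$, and (6) is the pull-back by
$$X_\emptyset\to X_I,\qquad(n_Iu,y)\mapsto\big(u,\mathrm{Ad}(n_I^{-1})y\big).\tag{8}$$
The composition of (8) with $\mu_I$ is $\mu_\emptyset$.

Let $Y_I$ be the ordinary variety obtained from $X_I$ by setting the odd coordinates to zero. At $(u,y)\in Y_I$, the differential of $\mu_I$ is invertible exactly when
$$d_I(y)=\det(\mathrm{ad}\,y\,|\,\mathfrak g/\mathfrak p_I)\ne0.$$
This is an ordinary determinant. Thus $B_I=\mathbb C[Y_I][d_I^{-1}]$ is étale over $A=\mathbb C[\mathfrak g^0]$.

By (8), each $B_I$ is a subring of the field $L=\mathbb C(Y_\emptyset)$, which does not depend on $\Pi$. Write $\mathbb C[J\mathfrak g]=A\otimes R$. Here $R$ is freely generated by the odd coordinates and by the derivatives of all coordinates.

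**Lemma 1.** *There is a canonical isomorphism $\mathbb C[JX_I][d_I^{-1}]\simeq B_I\otimes R$ of algebras over $A\otimes R$. Under it, the pull-back by (8) is the inclusion $B_I\otimes R\subset B_\emptyset\otimes R$.*

*Proof.* The even part of $\mathbb C[X_I][d_I^{-1}]$ maps onto $B_I$ with nilpotent kernel. Since $B_I$ is étale over $A$, this map has a unique $A$-algebra section.

Up to terms of degree at least three in the odd variables, the odd coordinates of $\mathfrak g$ pull back to an invertible linear transform of those of $X_I$. They therefore generate $\mathbb C[X_I][d_I^{-1}]$ freely over $B_I$.

By the chain rule, the $m$-th derivatives of the coordinates of $\mathfrak g$ equal the invertible Jacobian applied to the $m$-th derivatives on $X_I$, plus terms with lower derivatives. So they may replace the latter as free generators. This gives the isomorphism. Compatibility with (8) follows from uniqueness of étale lifts. ∎

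It follows that (3) and (6) are injective and preserve order for every $t$. We regard them as inclusions, and all symbols as elements of $L\otimes R$. For isotropic $\alpha$ we have $Y_\alpha=Y_\emptyset$. Hence an element of (7) has the same symbol in $L\otimes R$ for $\Pi$ and for $r_\alpha\Pi$.

**Lemma 2.** *If $\Gamma$ is sufficient, the intersection in $L$ of the rings $B_\alpha$, over all $\Pi\in\Gamma$ and $\alpha\in\Pi$, is $A$.*

*Proof.* The variety $Y_\emptyset$ is open in the variety of pairs consisting of an element of $\mathfrak g^0$ and a Borel subalgebra containing it. Over the regular semisimple elements, this is a Galois cover with group $W$. For non-isotropic $\alpha$, $Y_\alpha$ is open in the analogous variety for a minimal parabolic subalgebra. So $\mathbb C(Y_\alpha)$ is the fixed field of the reflection in $\alpha$.

An element $f$ of the intersection is therefore $W$-invariant, and so is a rational function on $\mathfrak g^0$. Suppose that it has a pole along an irreducible hypersurface $D$. Poles persist under étale pull-back. Hence $D$ misses the images of all the sets $\{d_\alpha\ne0\}\subset Y_\alpha$, and also the image of $\{d_\emptyset\ne0\}$.

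The last image contains every $x=\mathrm{Ad}(g^{-1})h$ such that no root vanishes on $h\in\mathfrak h$. To see this, recall that the $W$-translates of the big cell cover the connected group $G^0$. So $g=wbn$, with $b$ in the lower Borel subgroup and $n\in N\cap G^0$. Then $x=\mu_\emptyset(n,y)$, where $y=\mathrm{Ad}(b^{-1}w^{-1})h$ has Cartan component $w^{-1}h$.

The remaining elements form the union of the sets
$$D_\nu=G^0\cdot\big(\ker\nu+\mathfrak n\cap\mathfrak g^0\big)$$
over all roots $\nu$. Each $D_\nu$ is irreducible. It is also closed and proper, being the preimage of a proper closed subset of $\mathfrak h/W$. Thus $D=D_\nu$ for some $\nu$. By sufficiency we may take $\nu=\alpha\in\Pi$ with $\Pi\in\Gamma$.

No root of $\mathfrak u_\alpha$ is proportional to $\alpha$, so a generic $h\in\ker\alpha$ has $d_\alpha(h)\ne0$. But $\mu_\alpha(1,h)=h$ lies in $D$, a contradiction. Hence $f$ has no poles and is a polynomial. ∎

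## 4 Wakimoto Free Field Realization

We first check that the currents lie in each $\mathcal F_\alpha$. A *singular vector* is a non-zero homogeneous vector annihilated by $\mathfrak n\oplus z\mathfrak g[z]$. By (P1) and (P2), for $t\neq0$ a singular vector in $\mathcal F$ of weight $\mu$ satisfies
$$\mu\in\mathbb Z_{\ge0}\Pi,\qquad\text{degree}=\frac{(\mu,\mu+2\rho)}{2t}.\tag{9}$$

**Lemma 3.** *If $t\neq0$ and $K$ has no singular vector of positive degree, then $K=V_t(\mathfrak g)$.*

*Proof.* In degree zero, $Q_\alpha$ acts on $\mathbb C[N]$ as the vector field $S_\alpha$. The simple root vectors generate $\mathfrak n$, so $K_0=\mathbb C$.

Let $w\in K_d$ be a non-zero weight vector. The space $\mathcal U(\mathfrak n)\,\mathcal U(z\mathfrak g[z])w$ contains a singular vector, which must have degree zero. Hence $\mathcal U(z\mathfrak g[z])_d\,w\ne0$. So $K_d$ embeds in the dual of $\mathcal U(z\mathfrak g[z])_d$, which has the same dimension as $V_t(\mathfrak g)_d\subset K_d$. ∎

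For $\mathfrak l_\alpha$ and $\mu=n\alpha$, the degree in (9) is $n(n+1)\kappa_\alpha$. Lemma 3 and (5) then give
$$\ker Q_\alpha=\mathcal F_\alpha\qquad\text{if }\kappa_\alpha\notin\mathbb Q_{>0}.\tag{10}$$

**Lemma 4.** *For every $t\in\mathbb C$ and $\alpha\in\Pi$ we have $V_t(\mathfrak g)\subset\mathcal F_\alpha$. For isotropic $\alpha$, the two resulting embeddings of $V_t(\mathfrak g)$ in (7) coincide.*

*Proof.* By (10), the inclusion holds for infinitely many $t$. In fixed degree and weight, (6) is a finite matrix that is polynomial in $t$ and injective for all $t$. The condition $J_x\in\mathcal F_\alpha$ is therefore Zariski closed in $t$, so it always holds.

On symbols, both embeddings in (7) are the pull-back by $\mu_\alpha$. The two versions of $J_x$ thus differ by a one-form $\delta_x$ on $U_\alpha$. For $y\in\mathfrak u_\alpha$ we have $\delta_y=0$ by weight. The double pole of $J_y(z)J_x(w)$ then shows that $\delta_x$ vanishes on the vector field of $y$. These vector fields form a frame on $U_\alpha$, so $\delta_x=0$. ∎

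We can now state the main result.

**Theorem 1.** *Let $\Gamma$ be sufficient and let $t\in\mathbb C$ be arbitrary. The realizations (3) identify $V_t(\mathfrak g)$ with the set of families $w^\Pi\in\mathcal F^\Pi$, $\Pi\in\Gamma$, such that*

1. *$w^\Pi\in\mathcal F^\Pi_\alpha$ for every $\alpha\in\Pi$;*
2. *$w^\Pi=w^{r_\alpha\Pi}$ in (7) for every edge of $\Gamma$.*

*In particular, for Lie algebras, for $osp(1|2n)$, and for type I with distinguished $\Pi$,*
$$V_t(\mathfrak g)=\bigcap_{\alpha\in\Pi}M(U_\alpha)\otimes V_t(\mathfrak l_\alpha).\tag{11}$$

Any one member determines the family, so the theorem describes the image in each $\mathcal F^\Pi$.

*Proof.* By Lemma 4, every element of $V_t(\mathfrak g)$ gives such a family. Conversely, take a non-zero family. By condition 2 and connectedness, all its members have the same order $d$ and the same symbol $f\in L\otimes R$.

By condition 1, $f$ lies in every $B_\alpha\otimes R$. Expand $f$ in a basis of $R$ and apply Lemma 2 to the coefficients. This gives $f\in A\otimes R=\mathbb C[J\mathfrak g]$.

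So $f$ is the symbol of some $v\in V_t(\mathfrak g)$ of order $d$. Subtracting the family of $v$ lowers the order, and induction on $d$ finishes the proof. ∎

## 5 Screening Currents

The second result compares the image with the joint kernel $K$.

**Theorem 2.** *Let $t\ne0$.*

*(a) If no root has $\kappa_\nu\in\mathbb Q_{>0}$, then $K^\Pi=V_t(\mathfrak g)$ for every $\Pi$.*

*Now let $\mathfrak g$ be a Lie algebra, or of type I with distinguished $\Pi$.*

*(b) If no root has $\kappa_\nu\in\mathbb Q_{>0}\setminus\mathbb Z$, then $K=V_t(\mathfrak g)$.*

*(c) If all roots of some simple ideal of $\mathfrak g^0$ have $\kappa_\nu\in\mathbb Q_{>0}\setminus\mathbb Z$, then $K$ is infinite dimensional in some degree. In particular $K\ne V_t(\mathfrak g)$.*

For simply laced Lie algebras, and for $gl(m|n)$ and $sl(m|n)$, parts (b) and (c) decide every non-critical level. For example, with the supertrace form and $m,n\ge2$,
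$$K=V_t(\mathfrak g)\iff 1/t\notin\mathbb Q\setminus\mathbb Z.$$

The hypothesis of (b) is equivalent to simplicity of $V_t(\mathfrak g)$ for simple Lie algebras [19]. The same is true of (a) for simple Lie superalgebras with isotropic roots [19, 20].

We need multiple screening charges [7, 16, 17]. Let $\alpha$ be a simple root of a Lie algebra with $\kappa=\kappa_\alpha>0$. Suppose that $\ell=\kappa\,(r-1-\langle\lambda,\alpha^\vee\rangle)$ is an integer. Define
$$Q_\alpha^{(r)}=\int d\sigma\ \prod_{j=1}^rz_j^{\ell+1}S_\alpha(z_j)\prod_jE_\alpha^-(z_j)\prod_jE^+_\alpha(z_j)\ :\ \mathcal F(\lambda)\to\mathcal F(\lambda-r\alpha).\tag{12}$$
Here $\sigma$ is the probability measure on the torus $|z_j|=1$ with density proportional to $\prod_{i<j}|z_i-z_j|^{2\kappa}$. Rotation invariance leaves only finitely many terms on each vector.

Up to a non-zero constant, (12) is the integral of $s_\alpha(z_1)\cdots s_\alpha(z_r)$ over cyclically ordered points on the circle. Boundary terms vanish because $\kappa>0$, so (12) commutes with the currents.

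### 5.1 Levels of Equality

*Proof of (a).* Let $I=\{\alpha,\eta\}\subset\Pi$ with $\alpha$ isotropic. We first prove the statement for $\mathfrak l_I$. For $\mu=m\alpha+n\eta$ with $m,n\geq0$, the degree in (9) is
$$mn\,(\alpha,\eta)/t+n(n+1)\kappa_\eta.$$
If $(\alpha,\eta)=0$, this is never a positive integer, and Lemma 3 applies. Otherwise $\alpha+\eta$ is a root. If $\eta$ is isotropic, the degree is $mn\,\kappa_{\alpha+\eta}$, and Lemma 3 applies again.

In the remaining case, $2(\alpha,\eta)=-c(\eta,\eta)$ for a positive integer $c$. The degree is then an integer multiple of $\kappa_\eta$, so Lemma 3 applies unless $\kappa_\eta\in\mathbb Q_{<0}$. In that event, $\kappa_{\alpha+\eta}=(1-c)\kappa_\eta$ and the hypothesis force $c=1$. Then $I$ is the distinguished system of $sl(2|1)$, and (10) and (11) give the statement.

Now take $w\in K^\Pi$. By (10) it lies in $\mathcal F_\alpha$, so it defines $w'\in\mathcal F^{r_\alpha\Pi}$. We have just shown that $w\in\mathcal F_I$ for each $I=\{\alpha,\eta\}$. By Lemma 4 for $\mathfrak l_I$, the element $w'$ lies in $M(U_I)\otimes V_t(\mathfrak l_I)$ as well. Letting $\eta$ vary gives $w'\in K^{r_\alpha\Pi}$.

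Transporting $w$ along a spanning tree therefore produces a family that satisfies the conditions of Theorem 1. ∎

*Proof of (b).* By (10) and (11), it suffices to treat $sl(2)$ with $\kappa\in\mathbb Z_{>0}$; compare [8]. Then $Q$ is defined on every $\mathcal F(j\alpha)$, $j\in\mathbb Z$, and $Q^r$ is a non-zero multiple of $Q^{(r)}$.

By (9), a singular vector of positive degree has weight $n\alpha$ with $n\ge1$. It is unique up to scale. Indeed, $\mathcal F$ has the character of a Verma module, and non-critical Verma modules of affine $sl(2)$ are multiplicity free [21].

By (12), the coefficient of $\beta_{-\kappa n}^{\,n+1}|-\alpha\rangle$ in $Q^{(n+1)}|n\alpha\rangle$ is $\pm1$. So the singular vector is $Q^n|n\alpha\rangle$, and $Q$ does not annihilate it. Lemma 3 now applies. ∎

### 5.2 Levels of Inequality

*Proof of (c).* First let $\mathfrak g$ be a simple Lie algebra with its standard form, so that $t>0$. Write $\kappa_\alpha=q_\alpha/p_\alpha$ in lowest terms, with $p_\alpha\ge2$. We construct a non-zero intertwiner with image in $K$. It plays the role of the top element in the nilpotent part of the small quantum group.

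**Step 1.** Put $\lambda=-\sum p_\alpha\varpi_\alpha$, where the $\varpi_\alpha$ are the fundamental weights. Choose a reduced word for the longest element $w_0\in W$, with simple roots $\alpha_1,\dots,\alpha_l$. Define
$$\lambda_0=\lambda,\qquad r_j=-\langle\lambda_{j-1}+\rho,\alpha_j^\vee\rangle,\qquad\lambda_j=\lambda_{j-1}+r_j\alpha_j.$$
Since $\lambda+\rho$ is strictly antidominant, all $r_j$ are positive. Also $r_1=p_{\alpha_1}-1$ and $\lambda_l=w_0(\lambda+\rho)-\rho$. Consider
$$\Phi'=Q^{(r_1)}_{\alpha_1}\cdots Q^{(r_l)}_{\alpha_l}:\mathcal F(\lambda_l)\to\mathcal F(\lambda).$$

Every factor has $\ell=0$. With $\lambda$ held fixed, $\Phi'$ is therefore defined and continuous for all $t>0$, and it preserves degree. In degree zero it acts as $S_{\alpha_1}^{r_1}\cdots S_{\alpha_l}^{r_l}$. This operator is non-zero, and by Verma's identities [22] it is independent of the word.

For irrational $t$, the Sugawara formula excludes singular vectors of positive degree in $\mathcal F(\lambda)$. A degree preserving intertwiner that vanishes in degree zero is then zero. Hence $\Phi'$ is independent of the word for irrational $t$, and by continuity for all $t>0$.

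**Step 2.** In (12), the ghosts enter only through the modes of $S$. So $M(N)$ may be replaced by any $\mathfrak n((z))$-module $\mathcal M$ in which each vector is killed by some $z^j\mathfrak n[[z]]$.

We claim that a linear combination of products of operators (12) that vanishes for $M(N)$ vanishes for every such $\mathcal M$. It suffices to check the module induced from the trivial module of $z^j\mathfrak n[[z]]$. Map its generator to the functions on $N(\mathbb C[z]/z^j)$ inside (2). These maps have no common kernel, by the Poincaré–Birkhoff–Witt theorem and because $\mathcal U(\mathfrak n[z]/z^j)$ acts faithfully on such functions. This proves the claim.

Return to the given $t$ and shift all the weights $\lambda_j$ by $-\lambda$. The exponents become $\ell=-q_\alpha$, and we obtain an intertwiner
$$\Phi:\mathcal F(\lambda_l-\lambda)\to\mathcal F.$$
It arises from $\Phi'$ by the automorphism $S_\alpha(z)\mapsto z^{-q_\alpha}S_\alpha(z)$ of $\mathfrak n((z))$. By the claim, applied to this automorphism and its inverse, $\Phi$ is independent of the word and non-zero.

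**Step 3.** We verify Felder's relation $Q_\alpha Q_\alpha^{(p-1)}=0$ on $\mathcal F((p-1)\alpha)$, where $\kappa=q/p$. Put $z_j=e^{i\theta_j}$ with $0<\theta_j<2\pi$. A matrix element is the integral of a symmetric Laurent polynomial in $z_0,\dots,z_{p-1}$ against
$$\prod_{j\ge1}z_j^{-q}\Big(1-\frac{z_j}{z_0}\Big)^{2\kappa}\prod_{1\le i<j}|z_i-z_j|^{2\kappa}
=C\,e^{2\pi i\kappa m}\,e^{i(\kappa-q)\sum_{j\ge0}\theta_j}\prod_{0\le i<j}|z_i-z_j|^{2\kappa}.$$
Here $C$ is a constant and $m$ is the number of $j$ with $\theta_j<\theta_0$. Symmetrization produces the factor $\sum_{m=0}^{p-1}e^{2\pi i\kappa m}=0$.

The reduced word can begin with any simple root. Hence $Q_\alpha\Phi=0$ for all $\alpha\in\Pi$.

**Step 4.** For the highest root $\vartheta$, the zero mode of its current is $\partial/\partial\gamma_0^\vartheta$. This operator is surjective and locally nilpotent in each degree of a Fock module. It has the same properties on the image of $\Phi$. A non-zero degree component of that image must therefore be infinite dimensional.

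This proves (c) for simple Lie algebras. The reductive case follows by taking tensor products.

**Step 5.** For type I, let $I$ consist of the even simple roots. Then $\mathfrak l_I=\mathfrak g^0$, and $\mathfrak u_I$ is odd and abelian. Under (5), the odd screening charge takes the form $\sum_{\nu,m}\beta_{\nu,-m}\otimes\phi^\nu_m$. Here $\nu$ runs over the roots of $\mathfrak u_I$, and $\phi^\nu_m$ lowers the degree by $m$.

Let $x$ have degree $d$ and lie in the joint kernel for $\mathfrak g^0$. Put
$$w=\prod_\nu\beta_{\nu,-1}\cdots\beta_{\nu,-d}|0\rangle\otimes x.$$
The terms with $m\le d$ kill the first factor, since the $\beta_\nu$ are fermionic. The terms with $m>d$ kill $x$. So $w\in K$, and (c) follows from the case of $\mathfrak g^0$. ∎

## 6 Critical Level

Let $t=0$, so that $\pi$ is the commutative algebra of differential polynomials in the $a_h$. A central element of $V_0(\mathfrak g)$ lies in $\pi$ by (P1). Conversely, $\pi$ is central in $\mathcal F$. The centre is therefore
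$$\mathfrak z(\mathfrak g)=V_0(\mathfrak g)\cap\pi.\tag{13}$$
In the same way, $\mathcal F_\alpha\cap\pi=\mathfrak z(\mathfrak l_\alpha)$. We call this algebra $Z_\alpha$. As a differential algebra, it is generated by the $a_h$ with $\alpha(h)=0$ together with
$$\begin{cases}a_\alpha^2-(\alpha,\alpha)\,\partial a_\alpha&\text{if }(\alpha,\alpha)\ne0,\\[2pt] a_\alpha\,(\partial-a_{h_0})^j\,1,\quad j\ge0&\text{if }(\alpha,\alpha)=0,\end{cases}\tag{14}$$
where $h_0$ is any element with $\alpha(h_0)=1$.

The isotropic case is the theorem of Molev and Mukhin [10] for $gl(1|1)$. In the form given in [11], it says that the centre is generated by the coefficients of the pseudo-differential operator $a_\alpha(\partial-a_{h_0})^{-1}$. These are the elements (14), up to sign.

In the non-isotropic case, multiplying (P2) for $\mathfrak l_\alpha$ by $t$ and setting $t=0$ shows that the element (14) is central. Conversely, take a central element and restrict its symbol to the even part of $\mathfrak l_\alpha$. By the Raïs–Tauvel theorem [23], the result is a differential polynomial in the quadratic Casimir and the linear invariants. The symbol in $\pi$ is the further restriction to $\mathfrak h$. So we can subtract a differential polynomial in the stated generators and use induction on the order.

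It remains to make (7) explicit. For isotropic $\alpha$, the currents of $\mathfrak l_\alpha$ are
$$e=\beta,\qquad f=a_\alpha\gamma,\qquad J_h=a_h-\alpha(h):\gamma\beta:.$$
Invert the central field $a_\alpha$ and put $\beta'=a_\alpha\gamma$ and $\gamma'=\beta/a_\alpha$. These form a fermionic ghost pair, with
$$:\gamma'\beta':\ =-:\gamma\beta:-\ \partial a_\alpha/a_\alpha.$$
Hence $f=\beta'$, $e=a_\alpha\gamma'$ and $J_h=a'_h+\alpha(h):\gamma'\beta':$, where
$$a'_h=a_h+\alpha(h)\,\frac{\partial a_\alpha}{a_\alpha}.\tag{15}$$
This is the realization with simple root $-\alpha$. So the two images $P$ and $P'$ of a central element of $V_0(\mathfrak l_\alpha)$ satisfy $P'(a')=P(a)$. In type A, the substitution (15) is known from the Gaudin model [24].

Intersecting the conditions of Theorem 1 with $\pi$ now gives the third result.

**Theorem 3.** *Let $\Gamma$ be sufficient. The centre $\mathfrak z(\mathfrak g)$ is isomorphic to the algebra of families of differential polynomials $P^\Pi$, $\Pi\in\Gamma$, such that*

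1. *$P^\Pi\in Z_\alpha$ for every $\alpha\in\Pi$;*
2. *$P^{r_\alpha\Pi}(a')=P^\Pi(a)$ for every edge of $\Gamma$, with $a'$ given by (15).*

*In particular, for $gl(m|n)$, $sl(m|n)$ and $osp(2|2n)$ with distinguished $\Pi$,*
$$\mathfrak z(\mathfrak g)=\bigcap_{\alpha\in\Pi}Z_\alpha.$$

For Lie algebras this recovers the description of the centre as a classical $W$-algebra [9].

## 7 Examples

### 7.1 Case of $SL(2)$

At $k=0$ we have $\kappa_\alpha=1/2$, and $\Phi$ is the single charge $\mathcal F(\alpha)\to\mathcal F$. In degree one, its image consists of the fields
$$:f(\gamma)\beta:-\tfrac12f'(\gamma)\,a_\alpha$$
for all polynomials $f$. They all lie in $K$, but only those with $\deg f\le2$ are $SL(2)$ currents.

### 7.2 Case of $SL(2|1)$

Let $t=1/m$ with $m$ a positive integer. For the distinguished simple roots, Theorem 2(b) gives $K=V_t(\mathfrak g)$.

Now take two odd simple roots with $(\alpha_1,\alpha_2)=1$. The product $s_1(z)s_2(w)$ is regular, so $Q_1Q_2=\pm Q_2Q_1$. Also $Q_1^2=Q_2^2=0$. Hence $Q_1Q_2$ maps $\mathcal F(\alpha_1+\alpha_2)$ into $K$. The part of $Q_1Q_2|\alpha_1+\alpha_2\rangle$ containing no $a$'s is
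$$\sum_{j=0}^m(-1)^j\binom mjS_{1,-j}\,S_{2,j-m}|0\rangle,$$
which is non-zero by (2). Step 4 then gives $K\ne V_t(\mathfrak g)$.

So the kernel can depend on the choice of simple roots. Since $K=\mathcal F_{\alpha_1}\cap\mathcal F_{\alpha_2}$ here, the example also shows that sufficiency cannot be dropped from Theorem 1.

### 7.3 Case of $OSp(3|2)$

Let $(\epsilon,\epsilon)=1=-(\delta,\delta)$. The two vertices $\{\delta-\epsilon,\epsilon\}$ and $\{\epsilon-\delta,\delta\}$ form a sufficient graph. Put $u=a_\epsilon$ and $v=a_\delta$. Then (15) reads
$$u'=u-\partial\log(u-v),\qquad v'=v-\partial\log(u-v).$$
With brackets denoting generated differential algebras, Theorem 3 gives
$$\mathfrak z=\big\langle v,\ u^2-\partial u\big\rangle\ \cap\ \big\langle(u-v)(\partial+u)^j1,\ j\geq0\big\rangle\ \cap\ \big\langle u',\ v'^2+\partial v'\big\rangle.$$
As a check, the Sugawara vector
$$u^2-\partial u-v^2+\partial v=u'^2+\partial u'-v'^2-\partial v'$$
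lies in all three algebras.

## 8 Conclusions

We have identified the image of the free field realization of [3] at every level, removing the genericity assumption under which it was described in [4]. This gave explicit criteria for the screening description and the Harish-Chandra image of the critical centre.

Theorem 2 leaves some levels with a positive rational $\kappa_\nu$ undecided. They occur for the superalgebras not of type I, for non-distinguished simple roots, and when $\kappa_\nu$ is an integer on the long roots but not on the short ones. Theorem 1 holds in all these cases.

Theorem 3 characterizes the centre but does not list generators. The Molev–Ragoucy conjecture for $gl(m|n)$ [25] is thereby reduced to a question about the commutative algebra $\bigcap Z_\alpha$, which we have not settled.

## Appendix A Properties of the Currents

### A.1 Levi Subalgebras

Use (5), with exponential coordinates on $U_I$, and let $x\in\mathfrak l_I$. Conjugation by $x$ is a linear vector field on $U_I$. Let $J_x^{\rm gh}$ be the corresponding ghost bilinear.

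By (3), $J_x-J_x^{\rm gh}$ has the form (3) for $\mathfrak l_I$, up to a one-form. That one-form has weight in $\mathbb ZI$, so it contains no ghosts of $U_I$. Thus $J_x-J_x^{\rm gh}$ lies in $M(N_I)\otimes\pi$.

The currents $J^{\rm gh}$ have level $-\mathrm{str}_{\mathfrak u_I}(\mathrm{ad}\,x\ \mathrm{ad}\,y)$. On $\mathfrak l_I$ the trace forms satisfy $\mathrm{str}_{\mathfrak g}=\mathrm{str}_{\mathfrak l_I}+2\,\mathrm{str}_{\mathfrak u_I}$. Hence the differences satisfy (1) for $\mathfrak l_I$, with the same $t$. The screening property is inherited because $J^{\rm gh}$ supercommutes with $s_\alpha$ for $\alpha\in I$.

### A.2 Proof of (P1)

By (2), $\mathcal F$ is the tensor product of $\pi$, of $\mathbb C[JN]$, and of the enveloping algebra of the negative modes of $S$. For $x\in\mathfrak n$, the current $J_x$ supercommutes with $S$ and with $\pi$. This is because left and right translations commute and anomalies are excluded by weight.

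The non-negative modes of these $J_x$ act on $\mathbb C[JN]$ by right translations, whose only invariants are constants. An invariant vector therefore involves only the $S$'s, which have positive weight, and the $a$'s.

### A.3 Proof of (P2)

Let $L_m$ be the modes of the free field tensor. Then $L_1J_x$ is a function on $N$ with the weight of $x$. It vanishes for $x\in\mathfrak n$ by weight. For
$$J_h=a_h-\sum_{\nu>0}\nu(h):\gamma^\nu\beta_\nu:$$
it equals $2\rho(h)-2\rho(h)=0$. For a lowering generator, induction on the height shows that it is $\mathfrak n$-invariant. It is then a constant of non-zero weight, and so vanishes.

The currents are thus primary of conformal weight one for both tensors. The difference of the tensors commutes with all currents, so it lies in $\pi$ by (P1). It has degree two and is annihilated by all $a_{h,m}$ with $m>0$. Since $t\ne0$, it is zero.
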